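\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\jac}[2]{\left(\tfrac{#1}{#2}\right)}

\title[The exact range of $\SO(3)$-WRT invariants]{On the exact range of $\SO(3)$-Witten-Reshetikhin-Turaev invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the values taken by quantum invariants at roots of unity of odd order. For $N$ odd, a Laurent polynomial is congruent modulo $t^N-1$ to the Jones polynomial of a knot as soon as it satisfies Jones's divisibility condition. Likewise, the Witten-Reshetikhin-Turaev invariants of integral homology spheres at finitely many odd levels obey no constraint other than Habiro's theorem and triviality at level $3$. For manifolds with boundary, we show that at odd level $r\geq 5$, any linear combination of links which is congruent to the empty link modulo a fixed power of $r$ is equivalent to a single link. It follows that at prime level $p$, a vector of the TQFT is the invariant of a $3$-manifold if and only if it is one modulo a fixed power of $p$.

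As applications, we find the set of invariants of all closed $3$-manifolds at prime level, disprove Habiro's non-vanishing conjecture, realize congruence subgroups by cobordisms, and show that every ideal prime to $p$ is a Frohman-Kania-Bartoszynska ideal.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

\subsection{Quantum invariants and their values}
Quantum invariants are subject to strong arithmetic constraints. Jones \cite[\S 12]{Jones} showed that his polynomial satisfies
\begin{equation}\label{eq:jones}
V_K(t)\equiv 1 \mod (t-1)(t^3-1)
\end{equation}
for every knot $K$. His problem of characterizing the polynomials $V_K$ is recorded in \cite[\S 1.1]{Oht}. At a prime level $p$, the $\SO(3)$-Witten-Reshetikhin-Turaev invariant $RT_p(M)$ of a closed $3$-manifold belongs to $\Z[\zeta_p]$, by work of Murakami \cite{Mur} and Masbaum and Roberts \cite{MRo}. For an integral homology sphere $M$, Habiro \cite{Hab} proved that the invariants $\tau_\xi(M)$ at any finite set of roots of unity $\xi$ are the values of one polynomial with integer coefficients.

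Much less is known about which values actually occur. The available results come from the images of quantum representations of mapping class groups, and they are approximation statements. The density theorems of Freedman, Larsen and Wang \cite{FLW,LW} were used by Wong \cite{Wong} to show that the numbers $RT_p(M)$ are dense in $\C$. Masbaum and Reid \cite{MR} established strong approximation for the same representations. Recently, Detcherry, Godfard and Santharoubane \cite{DGS} proved that these representations are surjective modulo every maximal ideal $J$ prime to $p$, and deduced that colored invariants of links take arbitrary values modulo $J$.

A subset of $\Z[\zeta_p]$ can be dense in $\C$, meet every congruence class, and still be very sparse. These results therefore cannot tell whether a given cyclotomic integer is a quantum invariant. In this paper we answer that question. Here is a special case of what we prove.

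\begin{corollary}[of Theorem \ref{thm:spheres}]\label{cor:example}
Let $p_1,\dots,p_s\geq 5$ be distinct primes and let $x_i\in\Z[\zeta_{p_i}]$. There is an integral homology sphere $M$ with $\tau_{\zeta_{p_i}}(M)=x_i$ for all $i$ if and only if $x_i\equiv 1 \bmod (1-\zeta_{p_i})$ for all $i$.
\end{corollary}

\subsection{Exact surjectivity of the $\SO(3)$-theory}
Our first two theorems are converses to the results of Jones and Habiro at roots of unity of odd order.

\begin{theorem}\label{thm:knots}
Let $N$ be odd and let $P\in\Z[t^{\pm1}]$ satisfy $P\equiv 1\bmod (t-1)(t^3-1)$. Then there is a knot $K\subset S^3$ with $V_K\equiv P \bmod (t^N-1)$. One can take $K$ to be an iterated torus knot.
\end{theorem}

\begin{theorem}\label{thm:spheres}
Let $N$ be odd. A family of complex numbers $(x_\xi)_{\xi^N=1}$ equals $(\tau_\xi(M))_{\xi^N=1}$ for some integral homology sphere $M$ if and only if there is a polynomial $f\in 1+(q^3-1)\Z[q]$ with $x_\xi=f(\xi)$ for all $\xi$. One can take $M$ to be hyperbolic.
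\end{theorem}

We turn to manifolds with boundary. Let $r\geq 5$ be odd, let $\zeta$ be a primitive $r$-th root of unity and set $\Or=\Z[\zeta]$. The $\SO(3)$-TQFT of \cite{BHMV} attaches an $\Or[\frac1r]$-module $V_r(\Sigma)$ to a closed surface $\Sigma$, and a vector $RT_r(M,L)\in V_r(\partial M)$ to a framed link $L$ in a $3$-manifold $M$. We extend it linearly to combinations of links. The next theorem says that, near the empty link, linear combinations are unnecessary.

\begin{theorem}\label{thm:links}
Let $r\geq 5$ be odd and set $k=(r-1)(r-3)/4$. Let $M$ be a compact connected oriented $3$-manifold and let $x$ be an $\Or$-linear combination of framed links in $M$. Then there is a framed link $L\subset M$ such that
$$RT_r(M,L)=RT_r(M)+r^k\,RT_r(M,x).$$
\end{theorem}

Call a vector of $V_r(\Sigma)$ \emph{realizable} if it equals $RT_r(M)$ for some connected $3$-manifold $M$ with boundary $\Sigma$, containing no link. Our conventions for the framing anomaly are given in Section \ref{sec:surgery}. By a \emph{lattice} we mean a finitely generated $\Or$-submodule $\cS\subset V_r(\Sigma)$ with $\cS[\frac1r]=V_r(\Sigma)$.

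\begin{theorem}\label{thm:localglobal}
Let $r\geq5$ be odd, let $\Sigma$ be a closed oriented surface, possibly disconnected or empty, and let $\cS$ be a lattice in $V_r(\Sigma)$.
\begin{enumerate}
\item For every realizable vector $v$, there is an integer $\ell$ such that all vectors of $v+r^\ell\cS$ are realizable.
\item If $r=p$ is prime, then $\ell$ can be chosen independently of $v$. Thus a vector is realizable if and only if it is congruent modulo $p^\ell\cS$ to a realizable vector.
\end{enumerate}
\end{theorem}

At prime level, then, a single finite congruence condition at $p$ is the only obstruction to realizing a vector. There is no obstruction at the other primes, none at the archimedean places, and no global one.

Let us comment on the method. Exact realization calls for a way of adding invariants, hence for unipotent operators. Mapping class groups supply none, because they preserve a definite Hermitian form. We use cabling operations and curve operators instead. At odd level these are invertible, and their inverses are again realized by cables. A Dehn twist and its conjugate by a dual curve operator turn out to be simultaneously triangular, so their commutator is unipotent. A two-dimensional instance of this gives Theorems \ref{thm:knots} and \ref{thm:spheres}. For Theorem \ref{thm:links} we take a long iterated commutator, which survives only on the largest space attached to the one-holed torus, and we let the dual curve vary. The proofs do not use density or strong approximation.

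Several ingredients have a history. The link between cabling and Adams operations is due to Rosso and Jones \cite{RJ} and Morton \cite{Mor}. The behavior of quantum invariants under surgeries whose coefficients are prescribed modulo the level was studied by Lackenby \cite{Lac} and Gilmer \cite{Gil}. Gadgets that simulate arithmetic are standard in the complexity theory of the Jones polynomial, see for instance \cite{Kup}, but there one works approximately or up to scalars. The production of unipotent elements is also the key step in Venkataramana's arithmeticity theorem for Burau representations \cite{Ven}.

We do not treat roots of unity of even order, for which $2$-cabling is not invertible. We make the congruence condition of Theorem \ref{thm:localglobal} explicit only for closed manifolds. Finally, our results do not decide whether the image of the mapping class group itself is arithmetic.

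\subsection{Applications}

\subsubsection{The invariants of closed $3$-manifolds}
We normalize the invariants by $RT_p(S^3)=1$.

\begin{theorem}\label{thm:closed}
Let $p\geq5$ be a prime and let $h=1-\zeta$. An element $x\in\Z[\zeta]$ is the invariant $RT_p(M)$ of a closed connected $3$-manifold if and only if either $h$ does not divide $x$, or $h^{(p-3)/2}$ divides $x$.
\end{theorem}

For example, every element of $\Z[\zeta_5]$ occurs. The necessity of the condition follows from known results \cite{Mur,CM,GM}.

\subsubsection{Zeros of quantum invariants}
Habiro conjectured that $\tau_\xi(M)\neq0$ for all integral homology spheres $M$ and all roots of unity $\xi$ \cite[\S 12]{Hab}. Mroczkowski \cite{Mro} found infinitely many roots of unity that are zeros of Jones polynomials of knots, and showed that some others never are. We obtain a complete answer in odd order.

\begin{corollary}\label{cor:zeros}
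For a root of unity $\xi$ of odd order $r>1$, the following are equivalent:
\begin{enumerate}
\item $V_K(\xi)=0$ for some knot $K$;
\item $\tau_\xi(M)=0$ for some integral homology sphere $M$;
\item $r$ is neither a prime power nor three times a prime power.
\end{enumerate}
In particular, Habiro's non-vanishing conjecture fails at order $35$.
\end{corollary}

\subsubsection{Congruence subgroups and cobordisms}
If mapping classes are replaced by cobordisms, the surjectivity theorem of \cite{DGS} has a counterpart over $\Z[\zeta]$ itself.

\begin{corollary}\label{cor:cobordisms}
Let $r\geq5$ be odd and let $\cS$ be a lattice in $V_r(\Sigma_g)$. There is an integer $\ell$ such that every element of $1+r^\ell\End(\cS)$ is the operator of a connected cobordism from $\Sigma_g$ to itself. In particular, cobordisms realize a principal congruence subgroup of $\GL(\cS)$.
\end{corollary}

\subsubsection{Colored invariants and embedding obstructions}
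For knots in $S^3$, the next statement turns the congruences of \cite[Theorem 1.6]{DGS} into equalities. Let $\Lambda=\{0,2,\dots,r-3\}$ be the set of colors.

\begin{proposition}\label{prop:colored}
Let $r\geq5$ be odd. There is an integer $\ell$ with the following property. For every framed knot $K\subset S^3$ and every map $Z\colon\Lambda\setminus\{0\}\to r^\ell\Or$, some iterated cable $K'$ of $K$ satisfies
$$RT_r(S^3,K',c)=RT_r(S^3,K,c)+Z(c)\quad\text{for all }c\in\Lambda\setminus\{0\}.$$
\end{proposition}

The Frohman-Kania-Bartoszynska ideal \cite{FKB} of a $3$-manifold $X$ is generated by the invariants $RT_p(M)$ of the closed manifolds $M$ in which $X$ embeds.

\begin{corollary}\label{cor:ideals}
Let $p\geq5$ be a prime. Every ideal of $\Z[\zeta_p]$ prime to $p$, principal or not, is the Frohman-Kania-Bartoszynska ideal of a $3$-manifold with torus boundary.
\end{corollary}

\subsection{Organization of the paper}
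Section \ref{sec:prelim} recalls the $\SO(3)$-theory and collects formulas for cabling and surgery. Theorems \ref{thm:knots} and \ref{thm:spheres} are proved in Section \ref{sec:knots}. In Section \ref{sec:unipotent} we build unipotent operators out of links. We use them in Section \ref{sec:end} to prove Theorems \ref{thm:links} and \ref{thm:localglobal}. The applications are derived in Section \ref{sec:applications}.

\section{Preliminaries on $\SO(3)$-WRT invariants}
\label{sec:prelim}

\subsection{The Kauffman bracket and the TQFT}
Manifolds are compact and oriented, and links are framed. We use the Kauffman bracket with variable $A$ and $\langle\emptyset\rangle=1$, and we set $u=-A$. A trivial circle has value $\delta=-u^2-u^{-2}$ and a positive kink has value $u^3$. If $K\subset S^3$ is a knot with framing $f$, then
$$V_K(u^{-4})=u^{-3f}\langle K\rangle/\delta.$$

Let $r\geq3$ be odd and let $n=(r-1)/2$. Working \emph{at level $r$} means that $u=\zeta$ is a primitive $r$-th root of unity. We will often use that for an $r$-th root of unity $\xi\neq1$, the element $1-\xi$ divides $r$ and $1+\xi$ is a unit of $\Or$. In particular $\delta$ is a unit.

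For linear combinations $x,y$ of links in $M$, we write $x\doteq y$ if $RT_r(M,x)=RT_r(M,y)$. We need the following facts from \cite{BHMV}.
\begin{itemize}
\item The relation $\doteq$ is preserved when $M$ is embedded in a larger manifold, which may contain further links.
\item Links in a connected manifold $M$ span the module of $\partial M$. For $\Sigma$ closed, the operators of links in $\Sigma\times[0,1]$ span the endomorphisms of the module of $\Sigma$.
\item These modules have bases indexed by admissible colorings of trivalent graphs by $\Lambda$. On an edge of color $i$, with $a=i+1$, the meridian curve acts by $-(\zeta^{2a}+\zeta^{-2a})$ and the Dehn twist along it acts by $\zeta^{a^2-1}$.
\item These modules carry non-degenerate Hermitian forms. The operator $z_\gamma$ of a simple closed curve $\gamma$ is self-adjoint, and the standard basis for the closed torus is orthonormal.
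\end{itemize}
In a thickened surface, the product $xy$ is $x$ stacked above $y$.

\subsection{The solid torus and cabling}
The skein module of the solid torus is a polynomial ring in its core $z$. Write $z=-(w+w^{-1})$ and set
$$E_a=\frac{w^a-w^{-a}}{w-w^{-1}}\qquad(a\in\Z).$$
Thus $E_1=1$ is the empty link, $E_2=-z$, and the color $i$ corresponds to $(-1)^iE_{i+1}$. At level $r$, two polynomials are equivalent if and only if they agree at all $w\neq1$ with $w^r=1$. In particular $E_{a+r}\doteq E_a$. The positive twist $\theta$ of the solid torus acts by $\theta E_a=u^{a^2-1}E_a$. The unknot colored by $E_a$ has value $[a]=(u^{2a}-u^{-2a})/(u^2-u^{-2})$.

For coprime $b$ and $l$, let $\gamma_{b,l}$ be the curve on the boundary torus made of $b$ longitudes and $l$ meridians, with the surface framing. By the product-to-sum formula of Frohman and Gelca \cite{FG}, it acts on the skein module of the solid torus by
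\begin{equation}\label{eq:FG}
\gamma_{b,l}\,E_a=-u^{bl}\left(u^{2al}E_{a+b}+u^{-2al}E_{a-b}\right).
\end{equation}

Fix an odd integer $N$. For $b$ prime to $N$, let $j_b$ be the framed embedding of the solid torus into itself whose core is $\gamma_{b,N}$, pushed inside. Let $\psi^b$ be the ring endomorphism given by $w\mapsto w^b$.

\begin{lemma}\label{lemma:cabling}
At every level $r$ dividing $N$, the embedding $j_b$ induces $\psi^b$.
\end{lemma}
\begin{proof}
Since $u^N=1$, Equation \eqref{eq:FG} shows that $\gamma_{b,N}$ acts as multiplication by $-(w^b+w^{-b})=\psi^b(z)$. The image of $z^m$ under $j_b$ is $\gamma_{b,N}^m\cdot1$, which is therefore $\psi^b(z)^m$.
\end{proof}

\begin{lemma}\label{lemma:inverse}
Let $m>0$ be even with $2^m\equiv1\bmod N$. There is a link $I$ with $m-1$ components in the solid torus such that $zI\doteq1$ at every level $r$ dividing $N$.
\end{lemma}
\begin{proof}
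Place the curves $\gamma_{2^i,N}$, for $1\leq i\leq m-1$, on concentric tori. As in Lemma \ref{lemma:cabling}, we get
$$zI\doteq\prod_{i=0}^{m-1}\left(w^{2^i}+w^{-2^i}\right)=E_{2^m}\doteq1.\qedhere$$
\end{proof}

Hence every curve operator is invertible at odd level, and its inverse is the operator of a link.

\subsection{Surgery and the framing anomaly}
\label{sec:surgery}
The Kirby color is $\Omega=\sum_{a=1}^n[a]E_a$. Let $\Omega(L)$ denote the link $L$ colored by $\Omega$, and let $U_\pm$ be its value on the $\pm1$-framed unknot. Write $g(f)=\sum_{b\bmod r}\zeta^{fb^2}$. For $f$ prime to $r$ we have $g(f)=\jac fr g(1)$, where $\jac fr$ is the Jacobi symbol. If $af\equiv1\bmod r$, completing the square gives
\begin{equation}\label{eq:gauss}
\sum_{b=1}^n[mb][b]\,\zeta^{f(b^2-1)}=-\frac{g(f)}{\zeta^2-\zeta^{-2}}\;\zeta^{-f-a(m^2+1)}\,[am].
\end{equation}
In particular
\begin{equation}\label{eq:U}
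U_+=-\frac{\zeta^{-3}g(1)}{\zeta^2-\zeta^{-2}},\qquad U_-=-\jac{-1}{r}\zeta^6U_+,\qquad U_+U_-=\frac{-r}{(\zeta^2-\zeta^{-2})^2}.
\end{equation}

Suppose that an integral homology sphere $M$ is obtained by surgery on $L\subset S^3$, and that the linking matrix of $L$ has signature $(\sigma_+,\sigma_-)$. For $\xi=\zeta^4$, we have
$$\tau_\xi(M)=U_+^{-\sigma_+}U_-^{-\sigma_-}\langle\Omega(L)\rangle.$$
One sets $\tau_1(M)=1$. For homology spheres this agrees with the $\SU(2)$-invariant \cite{KM}, which is the one used in \cite{Hab}. Other conventions exchange $\xi$ and $\xi^{-1}$, and this does not affect our statements.

In general, $3$-manifolds carry an integer weight which resolves the framing anomaly. Changing it multiplies $RT_r$ by a power of $\kappa=U_+/D$, where $D^2=U_+U_-$. We choose the sign of $D$ so that $\kappa$ has even order. By \eqref{eq:U}, both $-1$ and $\zeta^3$ are then powers of $\kappa$. We scale the invariant of connected manifolds so that $RT_r(S^3,L)=\langle L\rangle$. If $M'$ is obtained from $M$ by surgery on a link $L$ with $m$ components, then for a suitable weight
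\begin{equation}\label{eq:surgery}
RT_r(M',x)=U_+^{-m}\,RT_r(M,x\sqcup\Omega(L)).
\end{equation}

Any two connected manifolds with boundary $\Sigma$ are related by surgery, and $U_+$ is a unit of $\Or[\frac1r]$. Hence the $\Or[\frac1r]$-span of the vectors $RT_r(M,L)$ depends on $M$ only up to a power of $\kappa$. We fix one such span as $V_r(\Sigma)$, with $V_r(\emptyset)=\Or[\frac1r]$, and we only use weights for which the span is $V_r(\Sigma)$. The set of realizable vectors is stable under multiplication by $-1$ and by $\zeta^3$.

The next lemma trades colored links for surgeries.

\begin{lemma}\label{lemma:chain}
Let $af\equiv1\bmod N$. Let $C_a$ be the link in the solid torus made of the core, a meridian of the core with framing $a$, and a meridian of the latter with framing $f$. At every level $r$ dividing $N$,
$$\Omega(C_a)\doteq-\jac{-a}{r}\zeta^{9-f-2a}\,U_+^3\,E_a.$$
Consequently, for any link $L$ in a connected manifold $M$, the vector $RT_r(M,L)$ is realizable. The same is true if $L$ is colored by elements $E_a$ with $a$ prime to $r$.
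\end{lemma}
\begin{proof}
Let $H(x)$ be the $\Omega$-colored core together with a meridian colored by $x$. Then $H(E_b)\doteq\sum_{m=1}^n[mb]E_m$, so that $H(E_1)=\Omega$ and $H^2=U_+U_-$. We have $\Omega(C_a)=H\theta^aH\theta^f\Omega$, and \eqref{eq:gauss} gives
$$\theta^aH\theta^f\Omega\doteq\jac ar\zeta^{3-f-2a}\,U_+\,H(E_a).$$
Applying $H$ and using \eqref{eq:U} proves the formula.

The factor $\zeta^{9-f-2a}$ is a power of $\zeta^3$, because $f\equiv a\bmod3$ when $3$ divides $r$. The last assertions follow from \eqref{eq:surgery}, on replacing each component of $L$ by a copy of $C_a$, with $a=2$ for an uncolored component.
\end{proof}

We also need to adjust the homology of a surgered manifold.

\begin{lemma}\label{lemma:twisting}
Let $N$ be odd and let $L\subset S^3$ be a link with linking matrix $B$.
\begin{enumerate}
\item Every symmetric integer matrix $B'\equiv B\bmod N$ is the linking matrix of a link $L'$ with $\langle\Omega(L')\rangle=\langle\Omega(L)\rangle$ at all levels $r$ dividing $N$.
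\item Let $\varepsilon=\pm1$. If $\det(\varepsilon B)\equiv1\bmod N$, then one can take $B'=\varepsilon P^TP$ with $P\in\SL_m(\Z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Inserting $\pm N$ full twists in a bunch of strands does not change the invariant, because $\theta^N=1$ on every color. Doing this to one strand, or to two strands from different components, changes $B$ by matrices which generate all symmetric multiples of $N$. This proves (1).

Modulo an odd prime power, non-degenerate symmetric forms are classified by rank and discriminant. So $\varepsilon B\equiv P^TP$ for some $P$, whose determinant is $\pm1$ and may be made $1$ by a reflection. The Chinese remainder theorem and the surjectivity of $\SL_m(\Z)\to\SL_m(\Z/N)$ give (2).
\end{proof}

\section{Jones polynomials and invariants of homology spheres}
\label{sec:knots}

The aim of this section is to prove Theorems \ref{thm:knots} and \ref{thm:spheres}. We fix an odd integer $N\geq3$, the case $N=1$ being trivial, and we set $R=\Z[u]/(u^N-1)$. An identity holds in $R$ if and only if it holds at every $N$-th root of unity.

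\subsection{An affine action of cabling}
Let $\eta=(N+1)/2$, and consider the embedding $\Phi=j_\eta\circ\theta\circ j_2$ of the solid torus into itself. For a framed knot $K$, let $K^\Phi$ and $K^\theta$ be the satellites of $K$ with patterns $\Phi$ and $\theta$. The first is an iterated cable of $K$, and the second is $K$ with its framing increased by one.

\begin{lemma}\label{lemma:affine}
In the ring $R$ we have
$$\langle K^\theta\rangle=u^3\langle K\rangle\qquad\text{and}\qquad\langle K^\Phi\rangle=u^8\langle K\rangle+1-u^8.$$
The framing of $K^\Phi$ is congruent modulo $N$ to that of $K$ plus $4$.
\end{lemma}
\begin{proof}
The first formula is clear. At $u=1$ every knot has bracket $-2$, so the second formula holds there. At a level $r\geq3$ dividing $N$, we have $\psi^2(z)=E_1-E_3$, and hence
$$\theta\psi^2(z)=E_1-u^8E_3=u^8\psi^2(z)+1-u^8.$$
As $2\eta\equiv1\bmod r$, the map $\psi^\eta$ is inverse to $\psi^2$. By Lemma \ref{lemma:cabling}, we get $\Phi(z)\doteq u^8z+1-u^8$, which proves the second formula.

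The cable $j_b$ of a knot with framing $f$ has framing $b^2f+bN$. So the framing of $K^\Phi$ is congruent to $4(\eta^2f+1)\equiv f+4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:knots}]
Let $G$ be the group of affine maps of $R$ generated by $x\mapsto u^3x$ and $x\mapsto u^8x+1-u^8$. Both generators have order dividing $N$, so every element of $G$ is a positive word in them.

Their commutator is the translation by $(u^3-1)(1-u^8)$. Conjugation multiplies a translation vector by $u^3$ or by $u^8$, and hence by any power of $u$. Therefore $[G,G]$ contains the translations by all elements of the ideal
$$\mathfrak a=(u^3-1)(u^8-1)R.$$
As $N$ is odd, we have $\mathfrak a=(t-1)(t^3-1)R$ for $t=u^{-4}$.

The element $\delta(P-1)$ lies in $\mathfrak a$. The translation by this element is a positive word in which the number of occurrences of each generator is a multiple of $N$. Apply the corresponding satellite operations to the $0$-framed unknot. By Lemma \ref{lemma:affine}, the result is an iterated torus knot $K$ whose framing is divisible by $N$, and
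$$\langle K\rangle=\delta+\delta(P-1)=\delta P\quad\text{in }R.$$
Since $\delta$ is not a zero divisor in $R$, we conclude that $V_K=P$ in $R$.
\end{proof}

\subsection{From knots to homology spheres}

\begin{lemma}\label{lemma:knotToSphere}
\begin{enumerate}
\item For every knot $K\subset S^3$, there is an integral homology sphere $M$ with $\tau_\xi(M)=V_K(\xi^{-1})$ whenever $\xi^N=1$.
\item There is an integral homology sphere $M$ with $\tau_\xi(M)=\xi^{-3}$ whenever $\xi^N=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both statements hold at $\xi=1$, so we work at levels $r\geq3$ dividing $N$.

(1) Choose a multiple $m$ of $2N$ with $2^m\equiv1\bmod N$. Give $K$ the framing $0$. Let $L$ be the split union of $K$ and of the link $I$ of Lemma \ref{lemma:inverse}, the latter being placed along a $0$-framed unknot. Then $L$ has $m$ components and $\langle L\rangle=\langle K\rangle/\delta=V_K(\xi^{-1})$.

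Replace each component of $L$ by the link $C_2$ of Lemma \ref{lemma:chain}, with $f=\eta$. This gives a link $\widehat L$ with $3m$ components. As $2N$ divides $m$, the signs and roots of unity cancel, and
$$\langle\Omega(\widehat L)\rangle=U_+^{3m}\,V_K(\xi^{-1}).$$
If $B$ is the linking matrix of $L$, then that of $\widehat L$ is, in blocks of size $m$,
$$\begin{pmatrix}B&1&0\\1&2&1\\0&1&\eta\end{pmatrix}.$$
Its determinant is $\det((2\eta-1)B-\eta)\equiv(-\eta)^m\equiv1\bmod N$. By Lemma \ref{lemma:twisting}, we may make this matrix unimodular and positive definite without changing the bracket. Surgery then gives the desired homology sphere.

(2) Apply Lemma \ref{lemma:twisting} with $\varepsilon=-1$ to the unlink with two components of framing $+1$. We obtain a link with unimodular negative definite linking matrix and with bracket $U_+^2$. By \eqref{eq:U}, the surgered manifold has invariant $U_+^2/U_-^2=\zeta^{-12}=\xi^{-3}$.
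\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spheres}]
Let $M$ be an integral homology sphere. By Habiro's theorem \cite{Hab}, there is $f\in\Z[q]$ with $f(\xi)=\tau_\xi(M)$ whenever $\xi^{3N}=1$. We have $\tau_\xi(M)=1$ when $\xi^3=1$, because the only color at level $3$ is $0$. Hence $q^3-1$ divides $f-1$.

Conversely, let $f=1+(q^3-1)f_1$, and let $j\geq0$ be congruent to $-f_1(1)$ modulo $N$. Then
$$q^{3j}f\equiv1\mod\big((q-1)(q^3-1),\,q^N-1\big).$$
By Theorem \ref{thm:knots} and Lemma \ref{lemma:knotToSphere}(1), some homology sphere has invariants $\xi^{3j}f(\xi)$. Its connected sum $M$ with $j$ copies of the manifold of Lemma \ref{lemma:knotToSphere}(2) has invariants $f(\xi)$.

It remains to make $M$ hyperbolic. By Myers \cite{Mye}, it contains a hyperbolic knot. By Thurston's Dehn surgery theorem, $\frac1{Ns}$-surgery on this knot gives a hyperbolic homology sphere for $s$ large. This surgery is presented by the knot with its Seifert framing, together with a meridian of framing $-Ns$. Giving the meridian the framing $0$ instead presents $M$. This changes neither the signature of the linking matrix nor the bracket at levels dividing $N$, so the invariants agree.
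\end{proof}

Corollary \ref{cor:example} follows from the Chinese remainder theorem. Indeed, the cyclotomic polynomials of distinct primes are comaximal in $\Z[q]$, and $\zeta_p^3-1$ generates the ideal $(1-\zeta_p)$ for $p\geq5$.

\section{Unipotent operators from links}
\label{sec:unipotent}

From now on we fix an odd level $r\geq5$. Note that the exponent of Theorem \ref{thm:links} is $k=n(n-1)$.

Let $\alpha$ and $\beta$ be simple closed curves on a surface which meet exactly once. A regular neighborhood $S$ of $\alpha\cup\beta$ is a one-holed torus. Let $\Pi$ be the polynomial in $z_\alpha$ which takes the value $1$ at $\delta$ and the value $0$ at $-(\zeta^{2a}+\zeta^{-2a})$ for $2\leq a\leq n$. It is the projector onto the color $0$ along $\alpha$. The goal of this section is the following.

\begin{proposition}\label{prop:transvection}
For every $x\in r^k\Or$, there is a link $L\subset S\times[0,1]$ with
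$$L\doteq1+x\,z_\beta\Pi.$$
Moreover $\Pi z_\beta\Pi\doteq0$.
\end{proposition}

\subsection{A pair of triangular operators}
For $0\leq j\leq n-1$, let $W_j$ be the complex TQFT space of $S$ with boundary color $2j$. The boundary of $S\times[0,1]$ is the double of $S$, whose TQFT space is $\bigoplus_j\End(W_j)$. So two combinations of links in $S\times[0,1]$ are equivalent if and only if they act in the same way on every $W_j$.

For $a\in\Z$, let $X_a\subset W_j$ be the eigenspace of $z_\alpha$ for the eigenvalue $-(\zeta^{2a}+\zeta^{-2a})$, so that $X_a=X_{-a}=X_{a+r}$. The admissibility conditions show that $X_a=0$ if $a$ is congruent modulo $r$ to an element of $[-j,j]$, and that $X_a$ is a line otherwise. In particular $\dim W_j=n-j$.

The curve $\beta$ adds one strand through the disk bounded by $\alpha$, which turns a color $i$ into the colors $i\pm1$. Hence
\begin{equation}\label{eq:fusion}
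z_\beta X_a\subset X_{a-1}+X_{a+1}.
\end{equation}
The operator $\Pi$ projects onto $X_1$, which is non-zero only for $j=0$. As $X_2\neq X_1$ in $W_0$, we already get $\Pi z_\beta\Pi\doteq0$.

Let $T$ be the Dehn twist along $\alpha$, which acts on $X_a$ by $\zeta^{a^2-1}$. Set
$$T'=z_\beta^{-1}\,T\,z_\beta,\qquad\mathcal B=\langle T,T'\rangle\subset\prod_j\GL(W_j).$$

\begin{lemma}\label{lemma:triangular}
The group $\mathcal B$ preserves a complete flag in each $W_j$. Every element of $[\mathcal B,\mathcal B]$ is a product of curve operators and of their inverses.
\end{lemma}
\begin{proof}
For $1\leq s\leq n-j$, set
$$F_s=X_{j+1}+X_{j+3}+\dots+X_{j+2s-1},\qquad F'_s=X_{j+2}+X_{j+4}+\dots+X_{j+2s}.$$
Since $r$ is odd, integers of the same parity in $[j+1,r-1-j]$ are distinct modulo $r$ and up to sign. So $F$ and $F'$ are complete flags, and $T$ preserves both. As $X_j=0$, Equation \eqref{eq:fusion} gives $z_\beta F_s\subset F'_s$. This is an equality because $z_\beta$ is invertible. Hence $T'$ preserves $F$.

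An element of $[\mathcal B,\mathcal B]$ is a word in $T$ and $z_\beta$ with total exponent $0$ in $T$. It is therefore a product of elements $T^iz_\beta^{\pm1}T^{-i}$, and $T^iz_\beta T^{-i}$ is the operator of the curve $T^i(\beta)$.
\end{proof}

\subsection{The action on the closed torus}
The space $W_0$ is that of the closed torus, and $z_\beta$ acts on it as multiplication by $z$. We use the basis $b_s=E_{2s-1}$, for $1\leq s\leq n$, which is adapted to the flag $F$. Note that $b_1=1$ and $b_n=E_{r-2}=z$.

In this basis, $[\mathcal B,\mathcal B]$ acts by upper unitriangular matrices with entries in $\Or$. Let $\sigma\colon[\mathcal B,\mathcal B]\to\Or^{n-1}$ be the homomorphism which records the entries in positions $(s-1,s)$, for $2\leq s\leq n$.

\begin{lemma}\label{lemma:superdiagonal}
The image of $\sigma$ contains $r^n\Or^{n-1}$.
\end{lemma}
\begin{proof}
Set $\lambda_s=\zeta^{4s(s-1)}$ and $\mu_s=\zeta^{4s^2-1}$. Then $Tb_s=\lambda_sb_s$ and $TE_{2s}=\mu_sE_{2s}$. From $zb_s=-E_{2s}-E_{2s-2}$ we get
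$$T'b_s\equiv\mu_sb_s-(\mu_s-\mu_{s-1})\,b_{s-1}\mod F_{s-2}.$$
Put
$$\chi_s=\lambda_{s-1}/\lambda_s=\zeta^{-8(s-1)},\qquad\chi'_s=\mu_{s-1}/\mu_s=\zeta^{-4(2s-1)}.$$
The commutator $TT'T^{-1}T'^{-1}$ has entry $c_s=(\chi_s-1)(\chi'_s-1)$ in position $(s-1,s)$. For $2\leq s\leq n$, neither $\chi_s$ nor $\chi'_s$ equals $1$. So $c_s$ divides $r^2$.

Conjugation by $T$ and by $T'$ shows that the image of $\sigma$ is stable under coordinatewise multiplication by $(\chi_s)$ and by $(\chi'_s)$. Since $\chi'_s/\chi_s=\zeta^{-4}$ does not depend on $s$, the image is an $\Or$-module. Apply to the vector $(c_s)$ the polynomial $\prod_{s'\neq s}(\chi-\chi_{s'})$. We find in the image the $s$-th coordinate vector multiplied by
$$c_s\prod_{s'\neq s}(\chi_s-\chi_{s'}).$$
The $\chi_s$ are pairwise distinct, so this number divides $r^2\cdot r^{n-2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transvection}]
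Write the complex conjugate $\overline x$ as a product $x_2\dotsm x_n$ with $x_s\in r^n\Or$. By Lemma \ref{lemma:superdiagonal}, there is $g_s\in[\mathcal B,\mathcal B]$ such that $\sigma(g_s)$ is $x_s$ times the $s$-th coordinate vector. Consider
$$g=[g_2,[g_3,\dots,[g_{n-1},g_n]\dots]],$$
which is simply $g_2$ if $n=2$. It lies in the $(n-1)$-th term of the lower central series of $[\mathcal B,\mathcal B]$.

For $j\geq1$, the group $[\mathcal B,\mathcal B]$ acts on $W_j$ by unitriangular matrices of size at most $n-1$. So $g$ acts trivially on $W_j$. On $W_0$, the only possible non-zero entry of $g-1$ is in position $(1,n)$. It is computed by the Lie bracket of the superdiagonals, and equals $x_2\dotsm x_n=\overline x$.

The adjoint $g^*$ is thus the identity on $W_j$ for $j\geq1$. On $W_0$, it sends $b_1$ to $b_1+xb_n$ and fixes the other basis vectors. In other words $g^*=1+xz_\beta\Pi$. By Lemma \ref{lemma:triangular}, and because curve operators are self-adjoint, $g^*$ is a product of curve operators and of their inverses. By Lemma \ref{lemma:inverse}, it is the operator of a link.
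\end{proof}

\section{End of proof of exact surjectivity}
\label{sec:end}

\subsection{Linear combinations of links}
Let $F$ be a connected planar surface and consider the handlebody $\mathcal H=F\times[0,1]$. Choose two points $P,Q\in F$ joined by a short arc $a_0$. Let $F^+\subset\mathcal H$ be the surface obtained from $F\times\{\frac12\}$ by attaching, on its upper side, a small unknotted tube with feet at $P$ and $Q$. Let $\alpha$ be a meridian of the tube. It bounds a disk on the lower side of $F^+$.

\begin{lemma}\label{lemma:span}
The skein module of $\mathcal H$ over $\Or$ is spanned by the simple closed curves $\beta\subset F^+$ which meet $\alpha$ exactly once.
\end{lemma}
\begin{proof}
Consider the relative skein module of $F\times[0,\frac12]$, with the two points $P$ and $Q$ on its top face. Let $\mathcal L$ be the submodule spanned by the simple arcs of $F$ from $P$ to $Q$, pushed inside and framed arbitrarily. Closing such an arc along the tube gives, up to framing, a curve $\beta$ as in the statement.

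Stacking a two-strand braid of $F$ on top of a simple arc gives a simple arc, so $\mathcal L$ is stable under braids. The half twist along $a_0$ equals $A+A^{-1}e$, where $e$ is the cup-cap tangle along $a_0$. So $\mathcal L$ is also stable under $e$.

Suppose that $\mathcal L$ contains $a_0$ stacked above a link $L_0$, and let $\gamma$ be a simple closed curve of $F$. Isotope $\gamma$ so that it meets $a_0$ exactly in $P$. Apply the braid which pushes $P$ once around $\gamma$, and then apply $e$. Up to framing, the result is $a_0$ stacked above $\gamma L_0$.

By induction, $\mathcal L$ contains $a_0$ stacked above any multicurve. Closing along the tube gives $\delta$ times this multicurve. Multicurves span the skein module of $\mathcal H$, and $\delta$ is a unit, so we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:links}]
Since $M$ is connected, the finitely many links appearing in $x$ lie in a handlebody $\mathcal H\subset M$. By Lemma \ref{lemma:span}, we can write $x=\sum_ix_i\beta_i$ with $x_i\in\Or$, where the curves $\beta_i\subset F^+$ meet $\alpha$ once.

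Proposition \ref{prop:transvection} provides links $L_i$ in a thickening of $F^+$ with
$$L_i\doteq1+r^kx_i\,z_{\beta_i}\Pi.$$
The projector $\Pi$ depends only on $\alpha$, and $\Pi z_{\beta_i}\Pi\doteq0$ for every $i$. Let $L$ be the link obtained by stacking all the $L_i$. All cross terms vanish, and
$$L\doteq1+r^k\sum_ix_i\,z_{\beta_i}\Pi.$$

Now view this identity in $M$. In each term, the copies of $\alpha$ which make up $\Pi$ lie below $\beta_i$. They bound disjoint disks which miss $\beta_i$, so each of them may be replaced by $\delta$. As the polynomial $\Pi$ takes the value $1$ at $\delta$, we get $L\doteq1+r^kx$ in $M$.
\end{proof}

\subsection{Realizable vectors}

\begin{proof}[Proof of Theorem \ref{thm:localglobal}]
Let $v=RT_r(M)$, and let $\cS_M$ be the $\Or$-span of the vectors $RT_r(M,L)$. By Theorem \ref{thm:links} and Lemma \ref{lemma:chain},
\begin{equation}\label{eq:open}
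\text{all vectors of }v+r^k\cS_M\text{ are realizable.}
\end{equation}
Since $\cS_M[\frac1r]=V_r(\Sigma)$, the module $\cS_M$ contains $r^j\cS$ for some $j$. This proves (1).

Assume now that $r=p$ is prime, and let $h=1-\zeta$. The knot $S^1\times\{*\}$ in $S^1\times S^2$ has invariant $0$. By Lemma \ref{lemma:chain} and a connected sum, the zero vector of $V_p(\Sigma)$ is realizable. By (1), there is $j_0$ such that all of $p^{j_0}\cS$ is realizable. This settles the case where $v\in p^{j_0}\cS$.

Suppose that $v\notin p^{j_0}\cS$. As $v\in\cS[\frac1p]$, this remains true after localizing at $h$. The localization of $\End(\cS)\cdot v$ at $h$ therefore contains that of $p^{j_0}\cS$. The $\Or$-span of the operators of links in $\Sigma\times[0,1]$ contains $p^{j_1}\End(\cS)$ for some $j_1$ which depends only on $\cS$. Placing these links in a collar of $\partial M$, we see that $\cS_M$ contains $p^{j_0+j_1}\cS$ after localizing at $h$.

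The same inclusion holds at every other prime, because $\cS_M[\frac1p]=V_p(\Sigma)$. Hence $\cS_M\supset p^{j_0+j_1}\cS$. By \eqref{eq:open}, we may take $\ell=k+j_0+j_1$.
\end{proof}

\section{Applications}
\label{sec:applications}

\subsection{The invariants of closed $3$-manifolds}
Let $p\geq5$ be a prime and let $\nu$ be the valuation at $h=1-\zeta$. By Theorem \ref{thm:localglobal}, it remains to understand the invariants modulo a power of $h$. We use iterated commutators of pure braids, as Stanford did for finite type invariants \cite{Sta}. The skein module of two-string tangles has basis $1$ and $e$.

\begin{lemma}\label{lemma:tangle}
For every $j\geq1$, there is a two-string tangle whose class is $y_0+y_1e$, with $\nu(y_0)=0$ and $\nu(y_1)=j$.
\end{lemma}
\begin{proof}
Two half twists have class $A^2(1+ce)$, where $c=(A^{-8}-1)/\delta$ has valuation $1$. Adding them to a tangle in one or the other direction acts on the column $(y_0,y_1)$, up to a unit, by $X=1+cX_0$ or by $Y=1+cY_0$, where
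$$X_0=\begin{pmatrix}0&0\\1&\delta\end{pmatrix},\qquad Y_0=\begin{pmatrix}\delta&1\\0&0\end{pmatrix}.$$
For $j=1$, apply $X$ to the trivial tangle. For $j\geq2$, apply the commutator $[X,[X,\dots,[X,Y]\dots]]$ of length $j$. It is congruent to $1+c^j\,\mathrm{ad}(X_0)^{j-1}Y_0$ modulo $h^{j+1}$.

The lower left entries of $\mathrm{ad}(X_0)Y_0$ and $\mathrm{ad}(X_0)^2Y_0$ are $\delta$ and $\delta^2-2$. Both are prime to $h$, since $\delta\equiv-2$. Finally $\mathrm{ad}(X_0)^3=\delta^2\,\mathrm{ad}(X_0)$, because $X_0^2=\delta X_0$. So the lower left entry of the commutator has valuation $j$ for all $j\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
We first check that the condition is necessary. If $H_1(M;\F_p)=0$, then $RT_p(M)$ is prime to $h$ by \cite{Mur}. Otherwise, the linking matrix of a surgery presentation of $M$ is congruent modulo $p$ to a singular symmetric integer matrix. By Lemma \ref{lemma:twisting}(1), we may assume that $b_1(M)>0$, at the cost of multiplying the invariant by a root of unity. Then $M$ contains a non-separating surface, and $h^{(p-3)/2}$ divides $RT_p(M)$ by the cut number theorem of Gilmer and Masbaum \cite[\S 15]{GM}.

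Conversely, let $\mathcal Z\subset\Or$ be the set of invariants of closed connected manifolds. It is stable under products, by connected sum. It contains the invariants of colored links in closed manifolds, by Lemma \ref{lemma:chain}. By Theorem \ref{thm:localglobal}, it contains $0$ and is a union of classes modulo some $p^\ell$.

The elements of $\mathcal Z$ prime to $h$ give a submonoid of the finite group $(\Or/p^\ell)^\times$, hence a subgroup $G$. The colored unknots have values $[a]\equiv a\bmod h$, so $G$ surjects onto $\F_p^\times$. The two closures of the tangle of Lemma \ref{lemma:tangle} have brackets $y_0\delta^2+y_1\delta$ and $y_0\delta+y_1\delta^2$. As $G$ also contains $\delta$, it contains
$$\frac{y_0\delta+y_1}{y_0\delta+y_1\delta^2}=1+\frac{y_1(1-\delta^2)}{y_0\delta+y_1\delta^2}.$$
Since $1-\delta^2\equiv-3\bmod h$, the last fraction has valuation exactly $j$. The successive quotients of the filtration by the subgroups $1+h^j\Or$ have order $p$. Hence $G=(\Or/p^\ell)^\times$, and $\mathcal Z$ contains all elements prime to $h$.

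It now suffices to realize each valuation at least $(p-3)/2$. The invariant of $S^1\times S^2$ is $D$ up to a root of unity, and $\nu(D)=(p-3)/2$ by \eqref{eq:U}. More generally, the closure in $S^1\times S^2$ of a four-string tangle has invariant $D$ times its trace on the module spanned by $1$ and $e$, up to a root of unity.

Put the tangle of Lemma \ref{lemma:tangle} on two of the four strings, so that it acts by $y_0+y_1X_0$. Follow it by the braid which rotates the four points by a quarter turn. Up to a root of unity, this braid exchanges $1$ and $e$. The trace of the composite is thus $y_1$ up to a root of unity, and the invariant has valuation $(p-3)/2+j$.
\end{proof}

\subsection{Zeros of quantum invariants}

\begin{proof}[Proof of Corollary \ref{cor:zeros}]
By \eqref{eq:jones} and Theorem \ref{thm:knots}, the set of values $V_K(\xi)$ is $1+(\xi-1)(\xi^3-1)\Z[\xi]$. By Theorem \ref{thm:spheres}, the set of values $\tau_\xi(M)$ is $1+(\xi^3-1)\Z[\xi]$. As $\xi-1$ divides $\xi^3-1$, each set contains $0$ if and only if $\xi^3-1$ is a unit. This happens exactly when the order of $\xi^3$ has at least two prime factors, which is condition (3).
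\end{proof}

\subsection{Congruence subgroups and cobordisms}

\begin{proof}[Proof of Corollary \ref{cor:cobordisms}]
Apply Theorem \ref{thm:localglobal}(1) to the vector of $\Sigma_g\times[0,1]$, which is the identity, and to the lattice $\End(\cS)$.
\end{proof}

\subsection{Colored invariants and embedding obstructions}

\begin{proof}[Proof of Proposition \ref{prop:colored}]
We have $\psi^2(E_a)\doteq-z^{-1}E_{2a}$. On the space $W_0$ of Section \ref{sec:unipotent}, it follows that
$$\theta=T\qquad\text{and}\qquad\psi^2\,\theta^4\,\psi^{(r+1)/2}=\zeta^{-3}\,T'.$$
By Lemma \ref{lemma:cabling}, both operators are induced by iterated cablings. Both have finite order. So every element of the image $G$ of $[\mathcal B,\mathcal B]$ in $\GL(W_0)$ is induced by an iterated cabling.

Let $\mathcal U$ be the group of unitriangular matrices of size $n$ over $\Or$. By Lemma \ref{lemma:superdiagonal} and taking commutators, $G$ meets each graded piece of the lower central series of $\mathcal U$ in a subgroup whose index divides a power of $r$. So the index of $G$ in $\mathcal U$ divides some $r^\ell$. As $\mathcal U$ is nilpotent, $G$ is subnormal, and hence contains all $r^\ell$-th powers.

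In particular $G$ contains the matrix which fixes $b_1$ and sends $b_s$ to $b_s+Z(2s-2)\,b_1$ for $s\geq2$. Since $b_s$ is the color $2s-2$ and $b_1$ is the empty link, the corresponding iterated cable of $K$ has the required invariants.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ideals}]
Let $J$ be an ideal prime to $p$. Choose $x_1\in J$ with $x_1\equiv1\bmod p^k$. As $\Or$ is a Dedekind domain, $J=(x_1,y)$ for some $y$. Setting $x_2=p^ky$, we still have $J=(x_1,x_2)$.

By Theorem \ref{thm:links} and Lemma \ref{lemma:chain}, there is a manifold $X$ with torus boundary and $RT_p(X)=x_1E_1+x_2E_2$. Let $J'$ be its Frohman-Kania-Bartoszynska ideal. The gluing pairing is perfect over $\Or[\frac1p]$, and realizable vectors span $V_p(\partial X)$. Hence $J'[\frac1p]=J[\frac1p]$. One Dehn filling of $X$ has invariant $x_1+[2]x_2\equiv1\bmod h$, so $J'$ is prime to $p$. Therefore $J'=J$.
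\end{proof}

\end{document}
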